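\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,fullpage}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\cO}{\mathcal O}
\newcommand{\cW}{\mathcal W}
\newcommand{\cM}{\mathcal M}
\newcommand{\cL}{\mathcal L}
\newcommand{\Mb}{\overline{\mathrm M}}
\newcommand{\vir}{\mathrm{vir}}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\Td}{Td}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\vd}{vd}

\begin{document}
\title{Integrality for stable maps to log Calabi--Yau pairs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a smooth projective complex variety and $D$ a simple normal crossings divisor with $-(K_X+D)$ nef. We prove that genus zero log Gromov--Witten invariants of $(X,D)$, divided by the product of the contact orders at the unconstrained markings, obey the Klemm--Pandharipande multiple cover formula with integer coefficients. This extends the genus zero integrality found by Bousseau, Brini and van Garrel for fifteen families of Looijenga pairs to every log Calabi--Yau pair, in every dimension. We also prove the Gross--Pandharipande--Siebert integrality conjecture for maximally tangent curves, together with its analogue in every dimension. The proofs express the BPS invariants through the trace of a permutation on the coherent cohomology of a space of stable log maps.
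\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Log Calabi--Yau pairs}
A \emph{pair} $(X,D)$ will mean a smooth connected projective complex variety $X$ of dimension $n$ with a simple normal crossings divisor $D=D_1+\dots+D_s$. It is \emph{log Calabi--Yau} if $K_X+D$ is numerically trivial, and \emph{semi-positive} if $-(K_X+D)$ is nef. Looijenga pairs are the basic examples in dimension two.

Bousseau, Brini and van Garrel \cite{BBvG} discovered that counts of rational curves on Looijenga pairs are much more divisible than their definition suggests. After division by the product of the contact orders, they are still governed by integer BPS numbers. For fifteen deformation families this is proved in \cite[Theorem 8.1]{BBvG}, together with an all-genus refinement, from closed formulas for the invariants.

The explanation offered there is a web of correspondences with local Calabi--Yau varieties, Lagrangian branes and quivers. These correspondences depend on special geometry. The local theory requires positivity of the components of $D$, and even then it can differ from the log theory \cite{NR}. We show that in genus zero the integrality needs none of this.

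\subsection{Summary of the main results}
For an arbitrary semi-positive pair we prove:
\begin{itemize}
\item[(i)] integrality of the BPS invariants defined as in \cite{BBvG}, including the division by all the contact orders (Theorem \ref{thm:A});
\item[(ii)] integrality of the BPS invariants of curves with a single contact point, at which an arbitrary incidence condition is imposed (Theorem \ref{thm:B});
\item[(iii)] a correspondence between the invariants in (i) and permutation-equivariant Euler characteristics (Theorem \ref{thm:C}).
\end{itemize}
The dimension, the number of contact points and the contact orders are arbitrary. The components of $D$ need not be nef, the boundary need not be maximal, and $X\setminus D$ need not be affine or rational.

\subsection{Enumerative problems}

\subsubsection{Log Gromov--Witten invariants}
A \emph{datum} $\Lambda$ consists of a non-zero curve class $\beta\in H_2(X,\Z)/\text{torsion}$ and two kinds of markings:
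\begin{itemize}
\item $m\geq1$ \emph{constrained} markings $x_1,\dots,x_m$, where $x_a$ has contact order $w_a\geq0$ with one component of $D$;
\item $l\geq0$ \emph{free} markings $t_1,\dots,t_l$, where $t_i$ has contact order $d_i>0$ with one component of $D$.
\end{itemize}
The contact orders with $D_j$ add up to $D_j\cdot\beta$. We write $k\mid\Lambda$ if $k$ divides $\beta$ and all contact orders, and then $\Lambda/k$ is again a datum.

The stack $\Mb^{\log}_\Lambda(X)$ of genus zero stable log maps \cite{AC,Chen,GS} has virtual dimension
\[
\vd(\beta)=-(K_X+D)\cdot\beta+n-3+m+l .
\]
Let $X_a=X$ if $w_a=0$, and otherwise let $X_a$ be the component of $D$ attached to $x_a$. Let $\ev$ be evaluation at the constrained markings, with values in $\prod_aX_a$. For an integral algebraic cycle $\gamma$ of codimension $\vd(\beta)$ on $\prod_a X_a$, put
\[
N_\Lambda(\gamma)=\int_{[\Mb^{\log}_\Lambda(X)]^{\vir}}\ev^*\gamma\ \in\mathbb Q .
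\]
We fix $\gamma$ and drop it from the notation.

\subsubsection{BPS invariants}
With $\mu$ the M\"obius function, define
\begin{equation}\label{eq:Omega}
A_\Lambda=\frac{(-1)^{D\cdot\beta-l}}{d_1\cdots d_l}\,N_\Lambda,
\qquad
\Omega_\Lambda=\sum_{k\mid\Lambda}\mu(k)\,k^{m-3}A_{\Lambda/k}.
\end{equation}
If $(K_X+D)\cdot\beta\neq0$, the terms with $k>1$ vanish for dimension reasons. For a Looijenga pair with one free marking on each of its $l$ boundary components and $m=l-1$ interior point conditions, $\Omega_\Lambda$ is the genus zero invariant $\Omega_d(Y(D))$ of \cite[Section 8]{BBvG}.

\subsubsection{K-theoretic invariants}
Let $\widetilde\Lambda$ be obtained from $\Lambda$ by replacing each $t_i$ with $d_i$ markings $z_{i,1},\dots,z_{i,d_i}$ of contact order one. Let $\sigma$ be the permutation $z_{i,j}\mapsto z_{i,j+1}$, of cycle type $(d_1,\dots,d_l)$. In Section \ref{sec:split} we construct a modification $\cM$ of $\Mb^{\log}_{\widetilde\Lambda}(X)$ with a virtual structure sheaf. Write $\pi$ for the universal curve and $f$ for the universal map. When $\gamma$ is a subvariety $\Gamma$, set
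\begin{equation}\label{eq:K}
\mathsf K_\Lambda=\Tr\Bigl(\sigma\,\Big|\,\chi\bigl(\cM,\cO^{\vir}\otimes\cL\otimes\ev^*[\cO_\Gamma]\bigr)\Bigr),
\qquad \cL=\bigl(\det R\pi_*f^*\cO(D)\bigr)^{-1},
\end{equation}
and extend linearly in $\gamma$. As a value of a virtual character of a finite group, $\mathsf K_\Lambda$ is an algebraic integer.

\subsection{Integrality: geometric motivation}
Consider the lines through a point of $\PP^2$, together with an ordering of their two intersections with a conic. They are parametrised by the conic itself. The involution exchanging the two intersections has two fixed points, namely the tangent lines, and each contributes $1/2$ to the holomorphic Lefschetz formula. The number of tangent lines is therefore twice a trace.

In general, a curve with contact orders $d_i$ is a $\sigma$-fixed point in a space of curves with ordered simple contacts, and its Lefschetz weight is
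\[
\prod_i\ \prod_{\lambda^{d_i}=1,\ \lambda\neq1}\frac1{1-\lambda}=\frac1{d_1\cdots d_l}.
\]
This is the origin of the denominator in \eqref{eq:Omega}.

The difficulty is that every stable log map with a suitable symmetry is also a fixed point, including maps that fall into $D$. We divide each such curve by its symmetry. The quotient is usually not a log map, since contact orders need no longer match at the nodes. It does retain enough structure to show that degenerate quotients move in families too small to meet $\gamma$. Only covers of non-degenerate curves remain, and their contributions can be computed.

\subsection{Integrality: results}
Let $(X,D)$ be a semi-positive pair.

\begin{thm}\label{thm:A}
Suppose that $m\geq2$, or that $m=1$ and $w_1=0$. Then $\Omega_\Lambda\in\Z$.
\end{thm}

In particular the theorem covers all invariants with insertions at interior markings. The next result concerns curves meeting $D$ once, with an insertion at the point of contact.

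\begin{thm}\label{thm:B}
Suppose that $m=1$, $l=0$ and $w=w_1>0$. Then the numbers $n_\Lambda$ defined by
\begin{equation}\label{eq:GPS}
N_\Lambda=\sum_{k\mid\Lambda}M_k(w/k)\,n_{\Lambda/k},
\qquad M_k(e)=\frac1{k^2}\binom{k(e-1)-1}{k-1},
\end{equation}
are integers, and so is $\Omega_\Lambda$.
\end{thm}

For surfaces, the integrality of $n_\Lambda$ was conjectured by Gross, Pandharipande and Siebert \cite[Conjecture 6.2]{GPS}. Theorem \ref{thm:A} is a consequence of the following correspondence.

\begin{thm}\label{thm:C}
Under the hypotheses of Theorem \ref{thm:A},
\[
(-1)^{D\cdot\beta-l}\,\mathsf K_\Lambda=
\begin{cases}
\sum_{k\mid\Lambda}k\,\Omega_{\Lambda/k}, & m=1,\\[2pt]
\sum_{k\mid\Lambda}\Omega_{\Lambda/k}, & m=2,\\[2pt]
A_\Lambda, & m\geq3.
\end{cases}
\]
\end{thm}

All our results are in genus zero and for algebraic insertions. We do not treat invariants with no constrained marking, nor the case $m=1$, $w_1>0$, $l>0$.

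\subsection{Integrality: implications and related work}

\subsubsection{Curves through a point}
The invariants of two-component Looijenga pairs in \cite{BBvG} count rational curves with two contact points passing through a point. For these, Theorem \ref{thm:A} reads as follows in any dimension.

\begin{cor}
Let $(X,D)$ be log Calabi--Yau, $m=1$, $w_1=0$, $l=2$, and let $\gamma$ be a point. Then $N_\Lambda\in\Z$. Let $p$ be a prime and $p^a\mid d_1d_2$. If $p\nmid\Lambda$ then $p^a\mid N_\Lambda$, and if $p\mid\Lambda$ then
\[
(-1)^{d_1+d_2}N_\Lambda\equiv(-1)^{(d_1+d_2)/p}N_{\Lambda/p}\pmod{p^a}.
\]
\end{cor}

\begin{proof}
Inverting \eqref{eq:Omega} gives $(-1)^{d_1+d_2}N_\Lambda=\sum_{k\mid\Lambda}(d_1/k)(d_2/k)\,\Omega_{\Lambda/k}$. The terms with $p\nmid k$ are divisible by $p^a$. The others form the same sum for $\Lambda/p$.
\end{proof}

\subsubsection{Other geometries}
A marking tangent to several components of $D$ becomes tangent to a single one after blowing up strata. This preserves semi-positivity and, by \cite{AW}, the invariants. The theorems then apply with each contact order replaced by the divisibility of the contact vector.

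Local geometries are covered too. Suppose that $H$ and $-(K_X+D+H)$ are nef and $H\cdot\beta>0$. The projective completion of $\cO_X(-H)$, with the preimage of $D$, is then semi-positive, and its stable maps of class $\beta$ lie in the zero section. Iterating, Theorem \ref{thm:A} applies to all the intermediate log/local geometries attached in \cite{BBvG} to a nef Looijenga pair.

\subsubsection{Earlier integrality theorems}
For $D=\emptyset$, integrality was conjectured by Klemm and Pandharipande \cite{KP} and proved symplectically by Ionel and Parker \cite{IP}. Results of this kind pass to pairs when a log/local correspondence is available, as for smooth nef divisors \cite{vGGR}. Geometries arising from branes in toric Calabi--Yau threefolds are treated in \cite{Yu,YZZ}. For surfaces, cases of Theorem \ref{thm:B} were proved by van Garrel, Wong and Zaimi \cite{vGWZ} and by Bousseau \cite{Bou}; see \cite{FT2} for a symplectic approach.

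\subsubsection{Sources of the method}
The use of quantum K-theory to prove BPS integrality goes back to Jockers--Mayr \cite{JM} and Chou--Lee \cite{CL}. The closest precedent is Chou's proof for semi-positive varieties without boundary \cite{Chou}, based on the work of Givental and Tonita \cite{GT}. Traces of permutations were introduced into quantum K-theory by Givental \cite{Giv}, and $\cL$ is a level structure in the sense of Ruan and Zhang \cite{RZ}. Definition \ref{def:weak} is a weakening of Farajzadeh-Tehrani's description of log maps by meromorphic sections \cite{FT1}. What we add is the splitting of a contact point into a cycle of simple ones, and the dimension bound of Proposition \ref{prop:dim}, which makes a logarithmic gluing formula unnecessary.

\section{Split contact orders}\label{sec:split}

\subsection{An ambient pair}
We write $T^{\log}$ for logarithmic tangent bundles.

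\begin{lem}
There is a pair $(P,\partial P=\partial_1+\dots+\partial_s)$ with $T_P^{\log}$ globally generated, and a closed embedding $X\subset P$ with $\partial_j|_X=D_j$.
\end{lem}

\begin{proof}
If $s=0$, take a projective space. Otherwise choose $H$ very ample with all $H-D_j$ base-point free. For each $j$, embed $X$ in a projective space using the sections $H^0(H-D_j)\oplus H^0(H)\to H^0(H)$. The first group of coordinates defines a linear subspace whose scheme-theoretic intersection with $X$ is $D_j$. So $X$ lifts to the blow-up $P_j$ of this subspace, and the exceptional divisor restricts to $D_j$.

The stabiliser of the subspace in the projective linear group is transitive on the exceptional divisor and on its complement. It contains a one-parameter subgroup fixing the divisor pointwise and scaling its normal bundle. Its Lie algebra therefore generates $T^{\log}_{P_j}$. Take $P=\prod_jP_j$.
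\end{proof}

The normal bundle $N_{X/P}=T_P^{\log}|_X/T_X^{\log}$ is globally generated. On a family of genus zero maps to $P$, respectively to $X$, put
\[
\mathbb T_P=\pi_*f^*T_P^{\log},\qquad \mathbb T_X=R\pi_*f^*T_X^{\log},\qquad E=\pi_*f^*N_{X/P}.
\]
Thus $\mathbb T_P$ and $E$ are vector bundles, and $\mathbb T_X=\mathbb T_P-E$ in K-theory. For ordinary stable maps with any number of markings, the closed embedding $\nu\colon\Mb_{0,\bullet}(X)\to\Mb_{0,\bullet}(P)$ has obstruction bundle $E$. It defines a virtual pull-back $\nu^!$, which commutes with proper push-forward and flat pull-back \cite{Man}.

Let $\mathfrak M^{\log}$ be the stack of genus zero prestable log maps to $[\mathbb A^s/\mathbb G_m^s]$. By \cite{AW} it is log smooth, and the virtual class of $\Mb^{\log}_\Lambda(X)$ is the virtual pull-back of its fundamental class for the obstruction theory $\mathbb T_X$.

We regard $\Lambda$ also as a datum on $P$. Since $T_P^{\log}$ is globally generated, $\Mb^{\log}_\Lambda(P)$ is smooth over $\mathfrak M^{\log}$. Hence it is normal, and it has a dense smooth open substack of \emph{non-degenerate} maps, meaning those with smooth domain not mapped into $\partial P$. The stack $\Mb^{\log}_\Lambda(X)$ is the part of class $\beta$ in the base change of $\Mb^{\log}_\Lambda(P)$ along $\nu$. On that part, functoriality of virtual pull-backs gives
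\begin{equation}\label{eq:vir}
[\Mb^{\log}_\Lambda(X)]^{\vir}=\nu^![\Mb^{\log}_\Lambda(P)].
\end{equation}

\subsection{The moduli space}
Resolution of singularities can be performed by blow-ups compatibly with smooth morphisms \cite{BM}. It therefore applies to algebraic stacks and is equivariant. Let $\mathfrak W\to\mathfrak M^{\log}$ be this resolution, and put
\[
\cW=\Mb^{\log}_{\widetilde\Lambda}(P)\times_{\mathfrak M^{\log}}\mathfrak W,
\qquad
\cM=\Mb^{\log}_{\widetilde\Lambda}(X)\times_{\mathfrak M^{\log}}\mathfrak W .
\]
Then $\cW$ is a smooth Deligne--Mumford stack with an action of $\sigma$. It is projective over a space of ordinary stable maps, so it is a quotient stack with projective coarse space. The normal cone of the closed substack $\cM\subset\cW$ embeds in $E$, and its K-theoretic intersection with the zero section is the class $\cO^{\vir}$ in \eqref{eq:K}. The line bundle $\cL$ extends to $\cW$ on replacing $D$ by $\partial P$.

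\subsection{Riemann--Roch}
Let $\cW^\sigma$ be the stack of pairs consisting of an object of $\cW$ and an isomorphism $g$ with its translate by $\sigma$. It is smooth and proper. Define $\cM^\sigma$ likewise. An equivariant vector bundle pulled back to either stack splits into eigenbundles for $g$.

For a line bundle with eigenvalue $\lambda$ and first Chern class $c$, put $\ch_g=\lambda e^c$, and put $\Td_g=c/(1-e^{-c})$ if $\lambda=1$ and $\Td_g=(1-\lambda^{-1}e^{-c})^{-1}$ otherwise. Extend $\ch_g$ additively and $\Td_g$ multiplicatively. If $g$ cyclically permutes $b$ line bundles with first Chern class $c$, and $g^b$ acts on them by $\lambda$, then their sum has
\begin{equation}\label{eq:ind}
\Td_g=\frac{c}{1-e^{-bc}}\quad(\lambda=1),\qquad\qquad
\Td_g=\frac1{1-\lambda^{-1}e^{-bc}}\quad(\lambda\neq1).
\end{equation}

We use two forms of the Riemann--Roch theorem, each applied to quotients by $\langle\sigma\rangle$.
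\begin{itemize}
\item[(RR1)] (Tonita \cite{Ton}.) For an equivariant K-theory class $\mathcal F$ on $\cM$,
\[
\Tr\bigl(\sigma\mid\chi(\cM,\cO^{\vir}\otimes\mathcal F)\bigr)=\int_{[\cM^\sigma]^{\vir}}\ch_g(\mathcal F)\,\Td_g(T_{\cW}-E),
\]
where $[\cM^\sigma]^{\vir}$ is defined by the embedding $\cM^\sigma\subset\cW^\sigma$ and the invariant part of $E$.
\item[(RR2)] (To\"en \cite{Toen}.) Let $\rho\colon\mathcal U\to\mathcal V$ be an equivariant proper birational morphism of smooth Deligne--Mumford stacks with quasi-projective coarse spaces, so that $R\rho_*\cO=\cO$. Then
\[
\rho_*\bigl(\Td_g(T_{\mathcal U})\cap[\mathcal U^\sigma]\bigr)=\Td_g(T_{\mathcal V})\cap[\mathcal V^\sigma].
\]
\end{itemize}

\section{Quotient curves}

\subsection{The quotient morphism}
A point of $\cW^\sigma$ gives a stable map $f\colon C\to P$ and an automorphism $g$ of $C$ with $fg=f$, $g(x_a)=x_a$ and $g(z_{i,j})=z_{i,j+1}$. Let $G=\langle g\rangle$, a finite group. We root the dual tree of $C$ at $x_1$. As $G$ fixes the root, no element of $G$ exchanges the branches of a node.

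The quotient $C/G$ is a nodal curve of genus zero. Mark it by the images of the $x_a$ and of the $z_{i,1}$, denoted $x_a$ and $t_i$. Let $f'\colon C'\to P$ be the stabilisation of $C/G\to P$, and let $h\colon C\to C'$ be the natural map. In characteristic zero, finite quotients preserve flatness and commute with base change, so we obtain a proper morphism
\[
\kappa\colon\cW^\sigma\longrightarrow\Mb_{0,m+l}(P).
\]
The $G$-invariant part of $Rh_*\cO_C$ is $\cO_{C'}$. Hence a family $f$ factors through $X$ if and only if $f'$ does. In that case the invariant part of $E$, with its map to the normal sheaf, is pulled back from the corresponding bundle for $f'$. So $\cM^\sigma$ is the part of the base change of $\kappa$ along $\nu$ on which $f$ has class $\beta$, and there
\begin{equation}\label{eq:fixvir}
[\cM^\sigma]^{\vir}=\nu^![\cW^\sigma].
\end{equation}

\subsection{Weak log structures}
For a marked genus zero prestable map $f\colon C\to P$, let $L_j=f^*\cO(\partial_j)$, with canonical section $\mathsf s_j$. For $u\in\Z^s$, let $T_u$ be the image of the cocharacter $u$ in $T=(\C^*)^s$.

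\begin{defn}\label{def:weak}
A \emph{weak log structure} of order $q\geq1$ on $f$ assigns to each component $C_v$ a vector $\eta_v\in\mathbb N^s$ and non-zero rational sections $\tau_{v,j}$ of $L_j^{q}|_{C_v}$. These sections have no zeros or poles away from the nodes and markings, and satisfy the following conditions.
\begin{itemize}
\item[(W1)] $\eta_{v,j}>0$ if and only if $\mathsf s_j$ vanishes on $C_v$. If $\eta_{v,j}=0$, then $\tau_{v,j}=\mathsf s_j^q$.
\item[(W2)] At a node joining $C_v$ to $C_{v'}$, let $u,u'\in\Z^s$ be the orders of vanishing of $\tau_v,\tau_{v'}$. Then $u$, $-u'$ and $\eta_{v'}-\eta_v$ are positive multiples of one another, possibly all zero. Moreover, the ratio of the leading coefficients of $\tau_v$ and $\tau_{v'}$ lies in $T_u$.
\end{itemize}
\end{defn}

Since $T_u=T_{u'}$, the last condition does not depend on the local coordinates on the branches.

\begin{lem}\label{lem:weak}
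Every map $f'$ in the image of $\kappa$ has a weak log structure.
\end{lem}

\begin{proof}
We start with the stable log map $f\colon C\to P$. Pull it back to the standard log point, with generator $\varepsilon$. After trivialising $L_j$, the log map lifts $\mathsf s_j$ to a section of the log structure of $C$. Near a smooth point with coordinate $x$, this section is $\alpha\,\varepsilon^{\eta_{v,j}}x^p$. Here $\alpha$ is a unit and $p$ is the contact order, which is zero at unmarked points. Setting $\varepsilon=1$ defines $\tau_{v,j}$.

At a node we have $xy=\varepsilon^\lambda$ with $\lambda>0$, and the section is $\alpha\,\varepsilon^cx^ay^b$. On the two branches it gives
\[
(\tau_{v,j},\eta_{v,j})=(\alpha x^{a-b},\,c+b\lambda),\qquad
(\tau_{v',j},\eta_{v',j})=(\alpha y^{b-a},\,c+a\lambda).
\]
Since $x,y,\lambda$ are independent of $j$, this is a weak log structure of order one, with $u'=-u$ at every node.

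The orders of $\tau_{v,j}$ add up to $\deg L_j|_{C_v}$. As the dual graph is a tree, the orders at the nodes are determined by these degrees and by the contact orders at the markings. They are therefore $G$-invariant. The product of the $G$-translates of $\tau$ and the sum of the $G$-translates of $\eta$ then form a $G$-invariant weak log structure of order $|G|$.

This structure descends to $C/G$. Indeed, on each branch the quotient map has the form $x\mapsto x^r$, which divides the orders by $r$ and preserves the leading coefficients.

It remains to contract the unstable components, one at a time. On such a component the $L_j$ are trivial. In a coordinate $x$ placing the special points in $\{0,\infty\}$, the sections are monomials in $x$. They have opposite orders and equal leading coefficients at $0$ and $\infty$. If both points are nodes, (W2) for them implies (W2) for the node created by the contraction. Otherwise we simply discard the component.
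\end{proof}

For a curve class $\alpha$ on $P$, put $\vd_P(\alpha)=c_1(T^{\log}_P)\cdot\alpha+\dim P-3+m+l$.

\begin{prop}\label{prop:dim}
Let $Z\subset\Mb_{0,m+l}(P,\alpha)$ be an irreducible closed substack contained in the image of $\kappa$. Then $\dim Z\leq\vd_P(\alpha)$. If equality holds, the general point of $Z$ is non-degenerate.
\end{prop}

\begin{proof}
Let $\mathfrak A$ be the stack of $(m+l)$-marked genus zero prestable curves with $s$ line bundles and a section of each. The morphism $\Mb_{0,m+l}(P,\alpha)\to\mathfrak A$ given by the $(L_j,\mathsf s_j)$ is smooth, with relative tangent bundle $\mathbb T_P$ of rank $c_1(T^{\log}_P)\cdot\alpha+\dim P$. It suffices to bound the dimension of the image of a dense open substack of $Z$ by $m+l-3$, and to analyse equality.

Only finitely many dual trees, degrees, orders $q$, orders of vanishing and vanishing patterns of the $\mathsf s_j$ arise in Lemma \ref{lem:weak}. We may thus fix these data, together with one choice of $\eta$ compatible with them. Let $e$ be the number of nodes and $e_1$ the number of nodes with $u\neq0$. Curves with the given dual tree form a stack of dimension $m+l-3-e$.

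Fix such a curve. The line bundles $L_j$ are unique up to isomorphism, and their automorphism group is $T$. The tuples $\tau$ with the prescribed orders and satisfying (W2) form a torsor under
\[
H=\Bigl\{(c_v)\in\prod_vT\ :\ c_v/c_{v'}\in T_u\text{ at every node}\Bigr\}.
\]
As the dual graph is a tree, $\dim H=s+e_1$. By (W1), $\tau$ determines the sections $\mathsf s_j$ up to finitely many choices.

Now view $\eta$ as a cocharacter of $\prod_vT$. It lies in $H$ by (W2). By (W1), it rescales only those $\tau_{v,j}$ for which $\mathsf s_j|_{C_v}=0$, so it does not affect the $\mathsf s_j$. Put $\iota=1$ if $\eta\neq0$ and $\iota=0$ otherwise. The possible tuples $(\mathsf s_j)$ then form a set of dimension at most $s+e_1-\iota$. After dividing by $T$, the dimension of the image in $\mathfrak A$ is at most
\[
(m+l-3)-(e-e_1)-\iota .
\]
This proves the bound. Equality forces $\eta=0$ and $e=e_1$. But $\eta=0$ means that no component maps into $\partial P$, and it gives $e_1=0$ by (W2). Hence $e=0$.
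\end{proof}

\begin{lem}\label{lem:datum}
Consider a point of $\cW^\sigma$ with $f'$ non-degenerate, and let $k$ be the degree of $h$. Then $k$ divides $\Lambda$ as a datum on $P$, and $f'$ has datum $\Lambda/k$.
\end{lem}

\begin{proof}
We have $f_*[C]=kf'_*[C']$. For $t\in C'$, the number $k\operatorname{ord}_t\mathsf s_j$ is the sum of the orders of $\mathsf s_j$ at the points over $t$ of the non-contracted components of $C$. Use the weak log structure of order one on $C$. Its orders cancel at the nodes and add up to zero on each contracted component. So this sum is the total contact order with $\partial_j$ of the markings in $h^{-1}(t)$.
\end{proof}

\subsection{Reduction to multiple covers}
Let $Z_k\subset\Mb_{0,m+l}(P)$ be the closure of the non-degenerate maps with datum $\Lambda/k$. It is the birational image of $\Mb^{\log}_{\Lambda/k}(P)$. For a general point $f'$ of a component of $Z_k$, the fibre $\kappa^{-1}(f')$ is smooth and proper, possibly empty. Put
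\begin{equation}\label{eq:ck}
c_k=\int_{\kappa^{-1}(f')}\ch_g(\cL)\,\Td_g(T_{\cW}-\mathbb T_P).
\end{equation}
We will see in Sections \ref{sec:covers} and \ref{sec:one} that, in the cases we consider, $c_k$ does not depend on the component.

\begin{prop}\label{prop:red}
If each $c_k$ is independent of the component of $Z_k$, then $\mathsf K_\Lambda=\sum_{k\mid\Lambda}c_kN_{\Lambda/k}$.
\end{prop}

\begin{proof}
We may assume that $\gamma$ is a subvariety $\Gamma$. Write
\[
\xi=\ch_g(\cL)\,\Td_g(T_{\cW}-\mathbb T_P)\cap[\cW^\sigma]=\sum_Va_V[V],
\]
with $V\subset\cW^\sigma$ integral closed substacks and $a_V\in\C$. By (RR1) and \eqref{eq:fixvir}, $\mathsf K_\Lambda=\sum a_VI(V)$, where
\[
I(V)=\int\ch(\ev^*[\cO_\Gamma])\,\Td_g(\mathbb T_X)\cap\nu^![V],
\]
the integral being taken over the part on which $f$ has class $\beta$.

Fix $V$ and let $Z=\kappa(V)$. By taking finite covers by schemes and then flattening, we find projective varieties $V',Z'$, generically finite surjections $V'\to V$ and $Z'\to Z$, and a flat morphism $\kappa'\colon V'\to Z'$ over $\kappa$. Up to the degree of $V'\to V$, we may compute $I(V)$ on $V'$. The map $\ev$ factors through $\kappa'$, so
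\begin{equation}\label{eq:flat}
\ch(\ev^*[\cO_\Gamma])\cap\nu^![V']=\kappa'^*\bigl(\ch(\ev^*[\cO_\Gamma])\cap\nu^![Z']\bigr).
\end{equation}

Suppose that $f$ has class $\beta$ and $f'$ has class $\beta'$ in $X$. Then $\beta-\beta'$ is effective, so $\vd(\beta')\leq\vd(\beta)$ by semi-positivity. The bundle $E$ for $f'$ has rank $\vd_P(\beta')-\vd(\beta')$. By Proposition \ref{prop:dim}, the part of $\nu^![Z']$ of class $\beta'$ has dimension at most $\vd(\beta')$. On the other hand, $\ch[\cO_\Gamma]$ begins with $\gamma$, in codimension $\vd(\beta)$.

Therefore \eqref{eq:flat} contributes only if $Z$ is a component of some $Z_k$ and $\vd(\beta')=\vd(\beta)$. In this case $h_*[C]=k[C']$ at the general point of $V$, and so at every point by specialisation. Thus $\beta=k\beta'$, and either $k=1$ or $(K_X+D)\cdot\beta=0$. The right side of \eqref{eq:flat} is the pull-back of the zero-cycle $\ev^*\gamma\cap\nu^![Z']$, so it is a combination of fibres of $\kappa'$.

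We claim that $\Td_g(\mathbb T_X)=1$ on each of these fibres. On a fibre, $f=f'h$ for a fixed map $f'\colon C'\to X$. If $k=1$, then $Rh_*\cO_C=\cO_{C'}$, so $\mathbb T_X$ is constant with trivial action. If $(K_X+D)\cdot\beta=0$, then $f'^*T^{\log}_X$ has degree zero on every component of $C'$, by semi-positivity. Its class in $K^0(C')=\Z\oplus\operatorname{Pic}C'$ is then $n$, and $\mathbb T_X=n\,R\pi_*\cO=n$ in equivariant K-theory. This proves the claim.

It follows that $I(V)=0$ if $\dim V>\dim Z$. If $\dim V=\dim Z$, then
\[
I(V)=\deg(V/Z)\int\ev^*\gamma\cap\nu^![Z],
\]
where the integral is over the part of class $\beta/k$. The sum of the numbers $a_V\deg(V/Z)$ is the coefficient of $[Z]$ in $\kappa_*\xi$, which is $c_k$. Summing over the components of $Z_k$ and applying \eqref{eq:vir} to $\Lambda/k$ completes the proof.
\end{proof}

\section{Multiple cover contributions}\label{sec:covers}

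In this section we assume that $m\geq2$, or that $m=1$ and $w_1=0$.

\begin{prop}\label{prop:ck}
Let $\delta=D\cdot\beta/k$. On every component of $Z_k$,
\[
c_k=\frac{(-1)^{(k-1)\delta}}{\prod_i(d_i/k)}\,a_k,
\qquad
a_k=\begin{cases}
\sum_{r\mid k}(k/r)\,\mu(r)/r^2, & m=1,\\[2pt]
\sum_{r\mid k}\mu(r)/r, & m=2,\\[2pt]
1\text{ if }k=1,\ \ 0\text{ if }k>1, & m\geq3 .
\end{cases}
\]
\end{prop}

The proof occupies Sections \ref{sec:shape}--\ref{sec:m1}.

\subsection{The shape of the covers}\label{sec:shape}

\begin{lem}\label{lem:shape}
Consider a point of $\cW^\sigma$ with $f'$ non-degenerate. Forget the markings $z_{i,j}$, stabilise, and denote the result again by $h\colon C\to C'$. The non-contracted components $C_1,\dots,C_b$ are permuted cyclically by $g$. Each is a cyclic cover of $C'$ of degree $r=k/b$, totally ramified over $x_1$. Moreover:
\begin{itemize}
\item[(i)] if $b=1$, then $C=C_1$;
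\item[(ii)] if $b\geq2$, then $m=1$, and $C$ is obtained by attaching $C_1,\dots,C_b$ to a contracted stable $(b+1)$-pointed curve $C_0$ containing $x_1$.
\end{itemize}
\end{lem}

\begin{proof}
The curve $C/G$ has a single non-contracted component. So the non-contracted components of $C$ form one orbit, and they are all at the same distance from the root. A maximal connected contracted subcurve not containing $x_1$ therefore meets only one of them. It contains at most one marking, since the $x_a$ are distinct in $C'$, and this contradicts stability.

Hence the only possible contracted subcurve contains $x_1$, and stability requires $b\geq2$ for it to exist. If $m\geq2$, then $x_2$ lies on a non-contracted component. That component is $g$-invariant, so $b=1$. Finally, $C'=C_1/\langle g^b\rangle$, and $g^b$ fixes the point of $C_1$ nearest to the root.
\end{proof}

\subsection{Letting the contact points collide}
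Let $\mathfrak C$ be the smooth stack of genus zero prestable curves $(C,x_1,\dots,x_m)$ with further smooth points $z_{i,j}$, which may coincide with each other and with the $x_a$. If $\mathfrak M_{0,m}$ is the stack of prestable curves, then in K-theory
\begin{equation}\label{eq:TC}
T_{\mathfrak C}=T_{\mathfrak M_{0,m}}+\sum_{i,j}T_{z_{i,j}}C .
\end{equation}

Let $\mathcal U\subset\Mb_{0,m}(P,\beta)$ be the open substack on which $f^{-1}(\partial P)$ is finite and contains no node. Let $\cW^\flat$ parametrise maps in $\mathcal U$ together with points $z_{i,j}$ such that the pull-back of each component of $\partial P$ is the divisor prescribed by $\widetilde\Lambda$. Then $\cW^\flat$ is finite over $\mathcal U$. It is smooth over $\mathfrak C$, with relative tangent bundle $\mathbb T_P$.

Let $\cW_{\mathcal U}\subset\cW$ be the preimage of $\mathcal U$. Stabilising with respect to the $x_a$ alone, while remembering the images of the $z_{i,j}$, defines an equivariant morphism $\rho\colon\cW_{\mathcal U}\to\cW^\flat$. Indeed, the condition on the divisors is closed and holds on the dense non-degenerate locus. The morphism $\rho$ is proper, and it is an isomorphism over the dense locus where $C$ is smooth and all the points are distinct. Both $\cL$ and $\mathbb T_P$ are pulled back from $\mathcal U$.

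By Lemma \ref{lem:shape}, the fibre $\kappa^{-1}(f')$ lies over $\mathcal U$; in case (ii) this uses $f'(x_1)\notin\partial P$. Whether the quotient is non-degenerate can be read off in $\cW^\flat$, and if it is, so can the quotient itself. Thus (RR2) gives
\begin{equation}\label{eq:light}
c_k=\int_F\ch_g(\cL)\,\Td_g(T_{\mathfrak C}),
\end{equation}
where $F$ is the fibre over $f'$ in $(\cW^\flat)^\sigma$. For general $f'$ it is smooth.

Explicitly, $F$ parametrises pairs $(h,g)$ as in Lemma \ref{lem:shape} together with arbitrary points $z_{i,1}\in h^{-1}(t_i)$. The remaining points are $z_{i,j}=g^{j-1}z_{i,1}$. Since $g$ has order $k$ and $k\mid d_i$, these points add up to $(d_i/k)h^*t_i$, as required. The choice of the $z_{i,1}$ defines a finite cover of degree $k^l$ of the stack of pairs $(h,g)$.

\subsection{The cases $k=1$ and $m\geq2$}
If $k=1$, then $F$ is a point and $g$ acts trivially on $C$. By \eqref{eq:ind} and \eqref{eq:TC}, $c_1=1/\prod_i d_i$.

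If $m\geq3$, then $g$ fixes three points of $C\cong\PP^1$. So $F$ is empty for $k>1$.

If $m=2$, then $h$ is the cyclic cover branched at $x_1$ and $x_2$. It has $k$ automorphisms, and there are $\phi(k)$ choices for $g$, where $\phi$ is Euler's function. The action on $T_{\mathfrak M_{0,2}}$ is trivial, so $\Td_g(T_{\mathfrak C})=1/\prod_i d_i$. The representation $H^0(C,h^*\cO(\delta))$ is the trivial one plus $\delta$ copies of the regular one, so $\ch_g(\cL)=(-1)^{(k-1)\delta}$. Hence $a_k=\phi(k)/k$, as claimed.

\subsection{The case $m=1$, $k>1$}\label{sec:m1}
Choose a coordinate $t$ on $C'$ with $x_1=\infty$.

\subsubsection{A family of cyclic covers}
Fix $r\geq2$ and a primitive $r$-th root of unity $\zeta$. Let $B$ be the weighted projective stack $\PP(r,r)$, with coordinates $y_0,y_1\in H^0(\cO(r))$. Put $\ell=c_1(\cO(1))$, so that $\int_B\ell=1/r^2$.

Let $S\to B$ be the projective completion of $\cO(1)$, with fibre coordinate $u$ and with $x_1$ the section at infinity. The rational map
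\[
t=(u^r+y_1)/y_0
\]
is resolved by blowing up $\Sigma=\{y_0=0,\ u^r+y_1=0\}$. We obtain a family $\mathcal C\to B$ of stable maps to $C'$, with the automorphism $u\mapsto\zeta u$. Over $y_0\neq0$ it is the universal cyclic cover of degree $r$ totally ramified over $\infty$. Over $y_0=0$ it consists of a contracted line with $r$ copies of $C'$ attached.

Let $\mathsf u$ denote $\cO(1)$ with eigenvalue $\zeta$. For $t\neq\infty$ we have
\begin{equation}\label{eq:classes}
T_{\mathfrak M_{0,1}}=-1-\mathsf u+\pi_*(T_S|_\Sigma),\qquad
T_{x_1}C=\mathsf u^{-1},\qquad
\pi_*\cO_{h^{-1}(t)}=\sum_{j=0}^{r-1}\mathsf u^{-j}.
\end{equation}
The last two formulas are immediate. For the first, $T_{\mathfrak M_{0,1}}=-R\pi_*\bigl((T_{\mathcal C}-\pi^*T_B)(-x_1)\bigr)$. The derived push-forward of $T_{\mathcal C}$ to $S$ is $T_S\otimes I_\Sigma$, and the vertical vector fields on $S$ vanishing along $x_1$ are spanned by $u\partial_u$ and $\partial_u$.

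The sheaf $\pi_*(T_S|_\Sigma)$ is supported on $\{y_0=0\}$, a divisor of class $r\ell$. Its fibre is two copies of the regular representation.

Finally, consider a point $z\in h^{-1}(t_i)$, defined over the corresponding cover of $B$. As a section of $S$ it has normal bundle $\cO(1)$, and it passes through $\Sigma$ over each zero of $y_0$. Therefore
\begin{equation}\label{eq:Tz}
c_1(T_zC)=(1-r)\ell .
\end{equation}

\subsubsection{The components of $F$}
Write $k=br$ with $r\geq2$. For $b=1$ we use the family $\mathcal C$ itself. For $b\geq2$, choose $C_0\in\Mb_{0,b+1}$ fixed by the cyclic permutation of its last $b$ markings. Attach $b$ copies of $\mathcal C$ at these markings, and let $g$ permute them so that $g^b$ acts by $u\mapsto\zeta u$.

These families contain every pair $(h,g)$ of Lemma \ref{lem:shape}. This is clear when the non-contracted components have degree at least two. Suppose that they have degree one. They are all at the same distance from the root, so they are attached to the leaves of the contracted tree. Each leaf carries the same number $r\geq2$ of them, and its stabiliser permutes these by a rotation. This is a fibre over $y_0=0$.

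Applying the same description repeatedly to the leaves shows that there are only finitely many choices for $C_0$. By the holomorphic Lefschetz formula on $\Mb_{0,b+1}$, whose structure sheaf has no higher cohomology,
\begin{equation}\label{eq:lef}
\sum_{C_0}\Td_g(T_{C_0}\Mb_{0,b+1})=1 .
\end{equation}
Our families single out one of the $b$ copies of $\mathcal C$, so together they cover the corresponding components with degree $b$.

\subsubsection{The integrand}
All integrals are over curves, so $\ell^2=0$. We have $\sum_i d_i=k\delta$. By \eqref{eq:ind} and \eqref{eq:Tz}, the points $z_{i,j}$ contribute to \eqref{eq:light} the factor
\[
\frac1{\prod_i d_i}\Bigl(1+\frac{k\delta(1-r)}2\,\ell\Bigr).
\]
Since $R\pi_*f^*\cO(\partial P)=1+\delta\,\pi_*\cO_{h^{-1}(t)}$, the last formula in \eqref{eq:classes} gives
\[
\ch_g(\cL)=(-1)^{(k-1)\delta}\Bigl(1+\frac{k\delta(r-1)}2\,\ell\Bigr).
\]
The terms in $\ell$ cancel, which is the reason for the twist by $\cL$. Together with the degree $k^l$ of the choice of the $z_{i,1}$, these factors give the prefactor in Proposition \ref{prop:ck}. It remains to show that $\Td_g(T_{\mathfrak M_{0,1}})$ integrates to $a_k$ over the stack of pairs $(h,g)$.

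The $b$ sheaves $\pi_*(T_S|_\Sigma)$ together carry two copies of the regular representation of $G$. They contribute
\[
1+2\Bigl(\frac12+\sum_{\lambda^k=1,\ \lambda\neq1}\frac1{1-\lambda}\Bigr)r\ell=1+kr\ell .
\]
The families with $b=1$ therefore give
\begin{equation}\label{eq:b1}
\sum_\zeta\int_B(1-\zeta^{-1}e^{-\ell})(1+k^2\ell)=\phi(k)-\mu(k)\bigl(1-k^{-2}\bigr).
\end{equation}

For $b\geq2$, the class $T_{\mathfrak M_{0,1}}$ is the sum of $T_{C_0}\Mb_{0,b+1}$, of $b$ copies of the class in \eqref{eq:classes}, and of the $b$ lines $\mathsf u^{-1}$ smoothing the attaching nodes. The first summand is accounted for by \eqref{eq:lef}. By \eqref{eq:ind}, the $b$ copies of $-1-\mathsf u+\mathsf u^{-1}$ contribute
\[
b\,\frac{1-\zeta^{-1}e^{-b\ell}}{1-\zeta e^{b\ell}}=-b\,\zeta^{-1}e^{-b\ell}.
\]
So these families give
\begin{equation}\label{eq:b2}
\frac1b\sum_\zeta\int_B\bigl(-b\,\zeta^{-1}e^{-b\ell}\bigr)(1+kr\ell)=-b\,\mu(r)\bigl(1-r^{-2}\bigr).
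\end{equation}
The right side of \eqref{eq:b2} vanishes for $r=1$, so we may include that term. Adding \eqref{eq:b1} and \eqref{eq:b2}, and using $\phi(k)=\sum_{r\mid k}(k/r)\mu(r)$, we obtain
\[
\phi(k)-\sum_{r\mid k}\frac kr\,\mu(r)\bigl(1-r^{-2}\bigr)=\sum_{r\mid k}\frac kr\,\frac{\mu(r)}{r^2}.
\]
This completes the proof of Proposition \ref{prop:ck}.\qed

\subsection{Proof of Theorems \ref{thm:A} and \ref{thm:C}}
Since $(k-1)\delta=D\cdot\beta-D\cdot\beta/k$, Propositions \ref{prop:red} and \ref{prop:ck} give
\[
(-1)^{D\cdot\beta-l}\,\mathsf K_\Lambda=\sum_{k\mid\Lambda}a_kA_{\Lambda/k}.
\]
Substituting the values of $a_k$ and comparing with \eqref{eq:Omega} proves Theorem \ref{thm:C}.

In particular, the algebraic integer $\mathsf K_\Lambda$ is rational, so it lies in $\Z$. If $(K_X+D)\cdot\beta\neq0$, then $\Omega_\Lambda=\pm\mathsf K_\Lambda$. Otherwise $\vd(\beta/k)=\vd(\beta)$, and Theorem \ref{thm:C} applies to every $\Lambda/k$ with the same $\gamma$. For $m\leq2$, induction on the divisibility of $\Lambda$ gives $\Omega_\Lambda\in\Z$. For $m\geq3$, all the $A_{\Lambda/k}$ are integers, and hence so is $\Omega_\Lambda$.\qed

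\section{Curves with one contact point}\label{sec:one}

We now prove Theorem \ref{thm:B}. Here $m=1$, $l=0$ and $w>0$, so $\sigma$ is the identity and $\mathsf K_\Lambda\in\Z$. The covers can now have components inside the boundary. We avoid computing their contributions: we show that they are universal, and then compare with a curve on a Looijenga pair.

\subsection{Universality}

\begin{lem}\label{lem:univ}
The number $c_k$ depends only on $k$ and $w/k$. Denoting it by $c_k(w/k)$, we have $c_1(w)=1$.
\end{lem}

\begin{proof}
Let $f'\in Z_k$ be non-degenerate. It meets a single component of $\partial P$. So only the open substack of $\mathfrak M^{\log}$ parametrising maps to $[\mathbb A^1/\mathbb G_m]$ is involved, together with its functorial resolution. The map $C'\to[\mathbb A^1/\mathbb G_m]$ is given by the divisor $(w/k)\infty$ on $\PP^1$.

An object of $\kappa^{-1}(f')$ consists of:
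\begin{itemize}
\item a one-pointed stable map $h\colon C\to C'$ of degree $k$;
\item a lift to $\mathfrak W$ of the composite $C\to C'\to[\mathbb A^1/\mathbb G_m]$;
\item an automorphism $g$ of these data such that $h$ identifies $C'$ with the stabilisation of $C/\langle g\rangle$.
\end{itemize}
This description involves only $k$ and $w/k$. In the integrand of \eqref{eq:ck}, the class $T_{\cW}-\mathbb T_P$ is the pull-back of the tangent complex of $\mathfrak W$, and $\cL$ is also pulled back from $\mathfrak W$. This proves the first assertion. For $k=1$ the fibre is a point and $g$ is the identity.
\end{proof}

\subsection{A model Looijenga pair}

\begin{lem}\label{lem:model}
For all $d,e\geq1$, the number $Q_d(e)=\sum_{k\mid d}c_k(ed/k)\,M_{d/k}(e)$ is an integer, and $Q_1(e)=1$.
\end{lem}

\begin{proof}
Let $Y$ be the projective completion of $\cO_{\PP^1}(e-2)$, with base coordinate $t$ and fibre coordinate $y$. Let $R$ be the zero section, $D_1$ the section $y=t^e/(t^2-1)$, and $D_2$ the section at infinity. Then $(Y,D_1+D_2)$ is a Looijenga pair. The curve $R$ is disjoint from $D_2$ and meets $D_1$ at one point, with contact order $e$.

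Consider one-pointed stable log maps of class $dR$. We claim that those with image $R$ form an open and closed substack. The image of a nearby map contains no boundary component. If a node on a non-contracted component maps to $D_1$, its contact order is positive. Counting degrees, the marking must then lie on the other side of this node. So each non-contracted component meets the boundary in at most one point. Rational curves with this property cannot move on a log Calabi--Yau surface: otherwise the logarithmic two-form would pull back to a non-zero logarithmic two-form on the product of $\mathbb A^1$ with a curve. The claim follows.

By \cite[Proposition 6.1]{GPS}, the $d$-fold covers of a rigid maximally tangent rational curve of contact order $e$ contribute $M_d(e)$ to the relative invariant. By \cite{AMW}, their logarithmic contribution is the same.

The proof of Proposition \ref{prop:red} applies unchanged to this open and closed substack, because $f$ and $f'$ have the same image. It shows that $Q_d(e)$ is the Euler characteristic of $\cO^{\vir}\otimes\cL$ on the corresponding part of $\cM$, and so it is an integer.
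\end{proof}

\subsection{Proof of Theorem \ref{thm:B}}
By Proposition \ref{prop:red}, Lemma \ref{lem:univ} and \eqref{eq:GPS},
\[
\mathsf K_\Lambda=\sum_{k\mid\Lambda}c_k(w/k)\,N_{\Lambda/k}=\sum_{d\mid\Lambda}Q_d(w/d)\,n_{\Lambda/d}.
\]
The left side is an integer. By Lemma \ref{lem:model} and induction on the divisibility of $\Lambda$, we get $n_\Lambda\in\Z$.

Substituting \eqref{eq:GPS} into \eqref{eq:Omega}, the coefficient of $n_{\Lambda/d}$ in $\Omega_\Lambda$ is
\[
\frac1{d^2}\sum_{j\mid d}\mu(d/j)\,(-1)^{je}\binom{j(e-1)-1}{j-1},\qquad e=w/d .
\]
For $e=1$ this is $-1$ if $d=1$, and $0$ otherwise. For $e\geq2$ it is, up to sign, the numerical Donaldson--Thomas invariant of the $(e-1)$-loop quiver in dimension $d$, which is an integer by \cite[Theorem 3.2]{Rei}. Hence $\Omega_\Lambda\in\Z$.\qed

\end{document}
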